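\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{set-up}[theorem]{Set-up}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}

\begin{document}

\title[The deformation class of a surface in $\PP^3$]{Deformation classes of surfaces in $\PP^3$ with arbitrarily many components, with applications to smooth limits of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J10, 14J29, 14J70, 14D06, 14M10}
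\keywords{Moduli of surfaces of general type, subcanonical maps, smooth limits of hypersurfaces}

\begin{abstract}
We study the connected component of the moduli space of surfaces of general type that contains the smooth surfaces of degree $d$ in $\PP^3$. We prove that it has at least as many irreducible components as $d$ has divisors congruent to $1$ modulo $4$. Hence the number of components is unbounded, and tends to infinity along a set of degrees of density one. Each new component meets the component of hypersurfaces, and the subcanonical map of its general member is a rational cover of a smooth quadric. For every prime $p\equiv1\pmod 4$ we also obtain a smooth limit of surfaces of degree $p$ that is not a surface in $\PP^3$. For threefolds the same construction gives limits with nodes, and we show that the kind of base point on which it relies never occurs on a smooth limit of dimension at least $3$.
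\end{abstract}

\maketitle

\section{Introduction}

In this article we study the varieties that are deformation equivalent to a smooth hypersurface. The basic examples are due to Mori \cite{Mor}: a suitable cyclic cover of a hypersurface deforms to a hypersurface of higher degree. Bangere, Gallego, Mukherjee and Raychaudhury \cite{BGMR} developed this phenomenon for covers of complete intersections of dimension at least $3$. They obtained moduli components with special loci along which the degree of a subcanonical morphism jumps. The morphisms in their work are unobstructed, and they ask whether special smoothings can produce subvarieties that are not complete intersections.

We show that, for surfaces, the deformation class of a hypersurface branches into many components, most of which contain no hypersurface at all. The branching takes place where the subcanonical system acquires base points. We now describe the results.

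\smallskip
\noindent{\bf Moduli of surfaces of general type.}
For $d\ge5$, let $\MM_d$ be the connected component of Gieseker's moduli space \cite{Gie} that contains the smooth surfaces of degree $d$ in $\PP^3$. A base point of a linear system is \emph{simple} if it is a reduced isolated point of the base scheme.

\begin{theorem}\label{main}
Let $d\geq5$. To the positive divisors $e$ of $d$ with $e\equiv1\pmod4$ there correspond pairwise distinct irreducible components $\MM_{d,e}$ of $\MM_d$ with the following properties.
\begin{enumerate}
\item $\MM_{d,1}$ is the closure of the locus of smooth surfaces of degree $d$ in $\PP^3$.
\item If $e>1$, a general surface $X$ in $\MM_{d,e}$ is smooth and $K_X=(d-4)L$, where $L$ is ample and $h^0(L)=4$. The system $|L|$ has exactly $d/e$ base points, all simple, and maps $X$ with degree $(d-d/e)/2$ onto a smooth quadric.
\item Every $\MM_{d,e}$ meets $\MM_{d,1}$ at a point corresponding to a smooth surface with ample canonical bundle.
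\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The space $\MM_d$ is reducible, except possibly when $d=2^j$ or $d=2^jp$ with $p\equiv3\pmod4$ prime. The space $\MM_{5^r}$ has at least $r+1$ irreducible components. For every $r$, the degrees $d$ such that $\MM_d$ has at least $r$ irreducible components form a set of density one.
\end{corollary}

For $d=5$ the two components are those of Horikawa's theorem on numerical quintics \cite{Hor}. Moduli spaces of homeomorphic surfaces with many irreducible components are known since the work of Catanese \cite{Cat}. Here all the components lie in one deformation class, that of a hypersurface. The table lists a few cases; the last two columns follow the order of the divisors $e$.

\begin{center}
\begin{tabular}{c|c|c|c}
\hline
$d$ & $e>1$ & base points of $|L|$ & degree over the quadric\\
\hline\hline
$5$ & $5$ & $1$ & $2$\\ \hline
$13$ & $13$ & $1$ & $6$\\ \hline
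$25$ & $5,\ 25$ & $5,\ 1$ & $10,\ 12$\\ \hline
$45$ & $5,\ 9,\ 45$ & $9,\ 5,\ 1$ & $18,\ 20,\ 22$\\ \hline
\end{tabular}
\end{center}

\smallskip
\noindent{\bf Smooth limits of hypersurfaces of prime degree.}
Mori's examples need the degree to be composite, and he asked whether a smooth limit of hypersurfaces of prime degree and dimension $n\ge3$ is always a hypersurface. Ottem and Schreieder \cite{OS} proved this for quintics and for septic threefolds. Plane curves are studied in \cite{DS}, and a smooth limit of $(3,7)$ complete intersection surfaces that is not a complete intersection is constructed in \cite{DLT}. For surfaces in $\PP^3$, the only prime for which we know an earlier counterexample is Horikawa's $p=5$. We obtain infinitely many.

\begin{theorem}\label{limits}
Let $k\geq1$ and $e=4k+1$.
\begin{enumerate}
\item There is a smooth limit of surfaces of degree $e$ in $\PP^3$ that is not isomorphic to a surface in $\PP^3$.
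\item There is a polarized limit of smooth threefolds of degree $e$ in $\PP^4$ whose singularities are $2k^2$ ordinary double points and whose limit linear system has a simple base point.
\end{enumerate}
\end{theorem}

The singularities in (2) cannot be avoided.

\begin{theorem}\label{nosimple}
Let $(X_0,L)$ be a smooth limit of hypersurfaces of dimension $n\geq2$. If $\operatorname{Pic}X_0=\mathbb ZL$, which is always the case when $n\geq3$, then the limit linear system has no simple base point.
\end{theorem}

We do not settle Mori's question for $n\geq3$, because Theorem~\ref{nosimple} says nothing about more complicated base schemes. Nor do we obtain anything on Hartshorne's conjecture, which motivates \cite{BGMR}.

\smallskip
\noindent{\bf The method and earlier work.}
For each $e=4k+1$ we construct one surface $X_0$ and two deformations of it. The first goes to hypersurfaces. The second goes to rational covers of a smooth quadric, and we prove that these covers keep their quadric and their base points under every further deformation. Cyclic covers then carry the picture from degree $e$ to every multiple of $e$.

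For $k=1$ the surfaces are Horikawa's, and their rings were studied by Griffin \cite{Gri}. The two systems of equations are versions of the extrasymmetric and rolling factors formats of Dicks and Reid (see \cite{Reid}). These formats have been used to join two moduli components in \cite{BCP} and \cite{CLP}. To our knowledge, the families with $k>1$, the rigidity statement in all degrees (Proposition~\ref{rigid}) and the unboundedness of the number of components are new.

\smallskip
\noindent{\bf Organization.}
Section~\ref{prelim} contains the preliminaries. In Section~\ref{hyp} we construct $X_0$ and deform it to hypersurfaces. In Section~\ref{quad} we deform it to covers of a smooth quadric and compute their section rings. Section~\ref{rig} contains the rigidity statement, and in Section~\ref{mod} we prove Theorem~\ref{main} and Corollary~\ref{cor}. Section~\ref{high} treats dimension at least $3$, and Section~\ref{open} lists open questions.

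\section{Preliminaries}\label{prelim}

We work over $\CC$. We write $\Delta$ for a disc with centre $0$, which we shrink whenever necessary, and $R(X,L)=\bigoplus_jH^0(X,L^j)$.

\begin{definition}
A \emph{polarized limit} of hypersurfaces of degree $d\geq 2$ and dimension $n\geq2$ is the central fibre $(X_0,L)$ of a flat projective family $p:\mathcal X\to\Delta$ with a line bundle $\mathcal L$, such that $|\mathcal L_t|$ embeds $X_t$ as a smooth hypersurface of degree $d$ for $t\ne0$. It is a \emph{smooth limit} if $X_0$ is smooth. The \emph{limit linear system} is the $(n+2)$-dimensional fibre of $p_*\mathcal L$ at $0$, viewed as a subspace of $H^0(X_0,L)$.
\end{definition}

\begin{remark}\label{pic}
A smooth variety $X$ deformation equivalent to a smooth hypersurface of dimension $n\geq 2$ is simply connected. So $\operatorname{Pic}X$ is a subgroup of the torsion free group $H^2(X,\mathbb Z)$. Hence the relation $K=(d-n-2)L$ is preserved in smooth polarized families. If $n=2$ and $d\geq5$, this relation determines $L$, and it shows that $L$ extends to every small deformation of $X$. If $n\geq3$, the Lefschetz theorem gives $\operatorname{Pic}X=\mathbb ZL$.
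\end{remark}

We use the following normal form twice.

\begin{lemma}\label{normal}
Let $\mathcal X\to\Delta$ be smooth of relative dimension $n$, and let $x_0,\dots,x_{n+1}$ be sections of a line bundle whose restrictions to $X_0$ have a simple base point $P$. After an invertible linear change of the $x_i$ with coefficients in $\CC\{t\}$, there are local coordinates $u_1,\dots,u_n,t$ at $P$ and a trivialization in which
\[
x_0=a(t)+\alpha(u,t),\qquad x_i=u_i\quad(1\le i\le n),\qquad x_{n+1}=\beta(u,t).
\]
Here $\alpha,\beta\in(u_1,\dots,u_n)^2$, and either $a=0$ or $a=t^m$ with $m\geq1$.
\end{lemma}

\begin{proof}
We may assume that $u_i=x_i$, $1\leq i\leq n$, and $t$ are local coordinates. Subtracting $\CC\{t\}$-linear combinations of these $x_i$, we remove from $x_0$ and $x_{n+1}$ the terms that are linear in $u$. The terms free of $u$ form a vector in $t\,\CC\{t\}^2$. An element of $\mathrm{GL}_2(\CC\{t\})$ takes it to $(0,0)$ or to $(t^m,0)$.
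\end{proof}

Let $\Sigma\subset\mathbb A^{10}$, with coordinates $T_{11},T_{12},T_{22},y_1,y_2,z_1,z_2,U,A,t$, be defined by the nine equations
\begin{align}
t^2A&=T_{12}^2-T_{11}T_{22},\label{e1}\\
T_{ij}U&=y_iy_j-Az_iz_j\qquad(1\le i\le j\le2),\label{e2}\\
tU&=z_1y_2-z_2y_1,\label{e3}\\
ty_1&=T_{12}z_1-T_{11}z_2,\qquad ty_2=T_{22}z_1-T_{12}z_2,\label{e4}\\
tAz_1&=T_{12}y_1-T_{11}y_2,\qquad tAz_2=T_{22}y_1-T_{12}y_2.\label{e5}
\end{align}
Adjoin $\epsilon$ with $\epsilon^2=A$. These equations are the coefficients of $1$ and $\epsilon$ in the $2\times2$ minors of
\begin{equation}\label{herm}
\begin{pmatrix}
T_{11}&T_{12}+\epsilon t&y_1+\epsilon z_1\\
T_{12}-\epsilon t&T_{22}&y_2+\epsilon z_2\\
y_1-\epsilon z_1&y_2-\epsilon z_2&U
\end{pmatrix}.
\end{equation}
They are preserved by exchanging the indices $1,2$ and changing the sign of $t$. Let $\Sigma^\circ\subset\Sigma$ be the open set where one of $T_{11},T_{22},z_1,z_2$ is nonzero.

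\begin{lemma}\label{sigma}
\begin{enumerate}
\item Where $t\ne0$, the scheme $\Sigma$ is defined by \eqref{e1}, \eqref{e3} and \eqref{e4}. Where $U\neq0$, it is defined by \eqref{e2} and \eqref{e3}.
\item The morphism $t:\Sigma^\circ\to\mathbb A^1$ is smooth of relative dimension $5$.
\item Its fibre $\Sigma^\circ_0$ is the quotient by $\mathbb G_m$ of
\[
\{(\zeta_1,\zeta_2,\sigma,\mu,\eta,A,U):\ \zeta\ne0,\ (\sigma,\mu)\ne0,\ \sigma U=\eta^2-A\mu^2\},
\]
where $\zeta_i,\sigma,\mu,\eta$ have weights $1,-2,-1,-1$. The quotient map is
\[
T_{ij}=\sigma\zeta_i\zeta_j,\qquad z_i=\mu\zeta_i,\qquad y_i=\eta\zeta_i.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Where $T_{11}\ne0$, all minors of \eqref{herm} vanish as soon as the four minors containing the top left entry do. These four can be solved for $T_{22},U,y_2,z_2$. So this part of $\Sigma$ is smooth and irreducible, with coordinates $T_{11},T_{12},y_1,z_1,A,t$.

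Where $z_1\neq0$, we can solve \eqref{e3}, \eqref{e4} and the first equation of \eqref{e2} for $T_{12},y_2,T_{22},A$. This gives a smooth irreducible sixfold with coordinates $T_{11},y_1,z_1,z_2,U,t$. It contains the irreducible sixfold $\Sigma\cap\{T_{11}z_1\neq0\}$, necessarily as a dense subset. So all nine equations hold on it, and it equals $\Sigma\cap\{z_1\neq0\}$. The same argument proves (1): solve for $A,y_1,y_2,U$ where $t\ne0$, and for $T_{ij},t$ where $U\ne0$.

Since $t$ is a coordinate in the charts $T_{11}\neq0$ and $z_1\neq0$, (2) follows by symmetry. For (3), normalize $\zeta_1=1$. The open set $\sigma\neq0$ has coordinates $\sigma,\zeta_2,\eta,\mu,A$, and the open set $\mu\ne0$ has coordinates $\sigma,\eta,\mu,\zeta_2,U$. They map isomorphically onto the fibres over $t=0$ of these two charts. The case $\zeta_2=1$ is symmetric.
\end{proof}

\section{A smooth limit of surfaces of degree $4k+1$}\label{hyp}

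\begin{set-up}\label{setup}
Fix $k\geq1$ and let $e=4k+1$. Give the variables $T_{11},T_{12},T_{22},w$ degree $1$, the variable $A$ degree $2$, and $y_1,y_2$ degree $2k+1$. Choose general forms $z_1,z_2$ of degree $2k$ and $U_1,U_2$ of degree $4k$ in $\CC[T_{11},T_{12},T_{22},w,A]$, and put
\[
U=T_{11}U_1+T_{22}U_2.
\]
Let $\mathcal X\subset\PP(1,1,1,1,2,2k+1,2k+1)\times\Delta$ be defined by \eqref{e1}--\eqref{e5}, with these forms substituted for $z_1,z_2,U$. Let $X_0$ be its central fibre and let $L=\OO_{X_0}(1)$.
\end{set-up}

\begin{proposition}\label{first}
The family $\mathcal X\to\Delta$ is smooth, $\OO_{\mathcal X}(1)$ is invertible, and for $t\neq0$ the fibre is a surface of degree $e$ in $\PP^3$. On $X_0$ the sections $T_{11},T_{12},T_{22},w$ have exactly one common zero $P$. It is a simple base point, and $A(P)\ne0$, $(y_1(P),y_2(P))\neq0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{sigma} (1), the fibre over $t\ne0$ is the surface
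\[
T_{22}z_1^2-2T_{12}z_1z_2+T_{11}z_2^2=t^2U,\qquad\text{with } A=(T_{12}^2-T_{11}T_{22})/t^2,
\]
of degree $e$ in the space $\PP^3$ with coordinates $T_{11},T_{12},T_{22},w$.

For $T=0$, the general forms $z_1,z_2$ have no common zero $(w,A)\neq0$. If $T=w=A=0$, then $y=0$ by \eqref{e2}. So the punctured affine cone over $X_0$ is the subscheme of $\Sigma_0^\circ\times\mathbb A^1_w$ cut out by the three equations that express $z_1,z_2,U$ as forms. By Lemma~\ref{sigma} (3), it is the quotient by $\mathbb G_m$ of
\begin{equation}\label{cone}
\widehat X=\{\zeta\neq0,\ (\sigma,w,A)\ne0,\ \ \mu\zeta_1=z_1,\ \ \mu\zeta_2=z_2,\ \ \eta^2=A\mu^2+\sigma U\},
\end{equation}
where $T_{ij}=\sigma\zeta_i\zeta_j$.

We claim that $\widehat X$ is smooth of dimension $4$. The monomials of degree $2k$ in $T_{ij},w,A$ have no common zero where $\zeta\neq0$ and $(\sigma,w,A)\ne0$. By Bertini's theorem, the first two equations of \eqref{cone} define a smooth fourfold $\widehat Y$ in the variables $\zeta,\sigma,w,A,\mu$. The functions $\sigma U$ have no common zero where $\sigma\neq0$, so $\widehat X$ is smooth there, again by Bertini.

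Suppose now that $\sigma=0$. Then $z\neq0$, so $\mu\ne0$. The Jacobian of $\mu\zeta-z$ with respect to $(\mu,\zeta)$ has rank $2$, because $z$ involves $\zeta$ only through $\sigma\zeta_i\zeta_j$. Thus $\sigma,w,A$ are part of a system of local coordinates on $\widehat Y$. The coefficient of $dA$ in the differential of $\eta^2-A\mu^2-\sigma U$ is $-\mu^2\neq0$. This proves the claim.

The three equations therefore cut $\Sigma_0^\circ\times\mathbb A^1_w$ transversally. By Lemma~\ref{sigma} (2), the punctured cone over $\mathcal X$ is smooth over $\Delta$ along the central fibre.

The group $\mathbb G_m$ of the grading acts freely where $(T,w)\ne0$. Where $\sigma=w=0$ we have $A\neq0$, the vector $\mu\zeta$ is a fixed nonzero multiple of $A^k$, and $\eta^2=A\mu^2\neq0$. So $A$ and $y$ are nonzero, and their degrees $2$ and $2k+1$ are coprime. Hence the action is free here too. It follows that $\mathcal X\to\Delta$ is smooth and that $\OO(1)$ is invertible. The two signs of $\eta$ are exchanged by $-1\in\mathbb G_m$, so $\sigma=w=0$ is a single point $P$. At $P$ the functions $\sigma,w$ are local coordinates on $X_0$, and the sections $T_{ij},w$ generate the ideal $(\sigma,w)$.
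\end{proof}

\section{Deforming to covers of a smooth quadric}\label{quad}

Consider the bigraded polynomial ring $C$ with the following variables and bidegrees.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
\hline
$\zeta_1,\zeta_2$ & $\xi_1,\xi_2$ & $w$ & $A$ & $\mu$ & $\eta$\\
\hline\hline
$(0,1)$ & $(1,-1)$ & $(1,0)$ & $(2,0)$ & $(2k,-1)$ & $(2k+1,-1)$\\
\hline
\end{tabular}
\end{center}
The quotient of $\{\zeta\ne0,\ (\xi,w,A,\mu,\eta)\neq0\}$ by $\mathbb G_m^2$ is a bundle of weighted projective spaces of dimension $5$ over $\PP^1$. Put $T_{ij}=\zeta_i\xi_j$ and $y_i=\eta\zeta_i$. Evaluate the forms of Set-up~\ref{setup} at $T_{11},T_{12},T_{22},w,A$. For $s\in\Delta$, let $Y_s$ be defined in this bundle by
\begin{equation}\label{second}
T_{12}-T_{21}=sw,\qquad \mu\zeta_1=z_1,\qquad\mu\zeta_2=z_2,\qquad\eta^2=A\mu^2+\xi_1^2U_1+\xi_2^2U_2.
\end{equation}

For $s=0$ the first equation says that $\xi=\sigma\zeta$, and the remaining ones become \eqref{cone}. So $Y_0=X_0$. It is smooth of the expected dimension and $\mathbb G_m^2$ acts freely on it. Hence the $Y_s$ form a smooth projective family for small $s$, the sheaf $L=\OO(1,0)$ is an ample line bundle, and $K_{Y_s}=(e-4)L$ by Remark~\ref{pic}.

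The common zeros of the $T_{ij}$ and $w$ on $Y_s$ are given by $\xi=w=0$, and the resulting equations do not involve $s$. So these sections have exactly one base point on $Y_s$, and it is simple.

For $s\neq0$ we eliminate $w$ using the first equation of \eqref{second}. We then regard $z_1,z_2$ as elements of
\[
S=\CC[T_{11},T_{12},T_{21},T_{22},A,y_1,y_2].
\]
Define
\begin{equation}\label{rel}
f=T_{11}T_{22}-T_{12}T_{21},\qquad r_j=T_{1j}z_2-T_{2j}z_1,\qquad\rho_j=T_{1j}y_2-T_{2j}y_1\qquad(j=1,2).
\end{equation}
Their degrees are $2$, $2k+1$ and $2k+2$.

\begin{proposition}\label{ring}
For all small $s$:
\begin{enumerate}
\item $H^1(Y_s,L^j)=0$ for all $j\in\mathbb Z$;
\item $H^0(Y_s,L)$ has dimension $4$ and is spanned by the $T_{ij}$ and $w$;
\item if $s\ne0$, then $R(Y_s,L)$ agrees with $S/(f,r_1,r_2,\rho_1,\rho_2)$ in degrees at most $2k+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
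Let $\pi:Y_s\to\PP^1$ be the projection. It is surjective, since four equations have a common zero in a weighted projective space of dimension $5$. The surface $Y_s$ is irreducible, so each fibre is a curve, and it is a weighted complete intersection. The coordinate ring of a fibre thus has depth $2$, and it is the full section ring of that fibre.

It follows that $\mathcal R_j=\pi_*L^j$ is locally free, commutes with base change, and is resolved by the Koszul complex of \eqref{second}. The first term of this complex is
\[
\mathcal P_j=\bigoplus\OO_{\PP^1}(a_1+a_2+b+c),
\]
where the sum runs over the monomials $\xi_1^{a_1}\xi_2^{a_2}\mu^b\eta^cw^iA^l$ of first degree $j$. The equations have bidegrees $(1,0)$, $(2k,0)$, $(2k,0)$ and $(4k+2,-2)$. So the other terms are sums of sheaves $\mathcal P_i$ and $\mathcal P_i\otimes\OO(2)$.

All these terms are sums of line bundles of nonnegative degree. Hence $\mathcal R_j$ is globally generated, $H^1(\mathcal R_j)=0$, and the Koszul complex stays exact on global sections. Thus $H^0(Y_s,L^j)$ is the part of bidegree $(j,0)$ of the quotient of $C$ by \eqref{second}.

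By relative duality, $R^1\pi_*L^j=\mathcal R_{e-4-j}^\vee\otimes\OO(-2)$. This has no sections because $\mathcal R_{e-4-j}$ is globally generated. The Leray spectral sequence now gives (1).

The subring $\bigoplus_jC_{(j,0)}$ is generated by $w$, $A$ and the entries of the $2\times4$ matrix $\zeta\otimes(\xi_1,\xi_2,\mu,\eta)$. The relations among them are the $2\times2$ minors of that matrix. Imposing the first three equations of \eqref{second} turns its third column into $(z_1,z_2)$. The minors are then those in \eqref{rel}, together with $z_1y_2-z_2y_1$, which has degree $4k+1>2k+2$. The last equation of \eqref{second} contributes only in degrees at least $4k+2$. This gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limits} (1)]
By Proposition~\ref{first}, $X_0$ is a smooth limit of surfaces of degree $e$. Suppose that $X_0$ is a surface in $\PP^3$. Its canonical bundle is ample with $K^2=e(e-4)^2$, so its degree is $e$. By Remark~\ref{pic}, its hyperplane bundle is $L$. But $|L|$ has the base point $P$, by Proposition~\ref{ring} (2). This is a contradiction.
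\end{proof}

\section{Rigidity of the quadric and of the base points}\label{rig}

The surface $X_0$ also maps to a quadric, namely a cone, and it deforms to a hypersurface. We now show that this cannot happen once the quadric is smooth. The reason is that a generic $2\times2$ matrix, unlike a symmetric one, cannot be turned into its adjugate by row and column operations.

\begin{proposition}\label{rigid}
Let $(X,L)$ be a smooth polarized surface such that:
\begin{enumerate}
\item[(a)] $H^1(X,L^j)=0$ for $0\leq j\leq2k+2$;
\item[(b)] $R(X,L)$ agrees with $S/(f,r_1,r_2,\rho_1,\rho_2)$ in degrees at most $2k+2$, where one of $z_1,z_2$ contains the monomial $A^k$;
\item[(c)] $|L|$ has exactly $b$ base points, all simple.
\end{enumerate}
Let $(\mathcal X,\mathcal L)\to\Delta$ be any deformation of $(X,L)$. Then for all small $t$ we have $h^0(L_t)=4$, the image of $X_t$ under $|L_t|$ lies on a smooth quadric, and $|L_t|$ has exactly $b$ base points, all simple.
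\end{proposition}

\begin{proof}
Let $O=\CC\{t\}$. By (a), for $j\le2k+2$ the $O$-module of sections of $\mathcal L^j$ is free and reduces to $H^0(X,L^j)$ modulo $t$. Lift the generators of $S$ to sections. By Nakayama's lemma, in degrees at most $2k+2$ the section ring is $(S\otimes O)/I$, where $I$ is generated by lifts $\tilde f,\tilde r_j,\tilde\rho_j$ of the relations. Moreover $I\cap t(S\otimes O)=tI$ in these degrees.

For degree reasons we can write
\[
\tilde f=q(T)+c\,A,\qquad\tilde r_j=r_j'(T,A)+\beta_j(y),\qquad\tilde\rho_j=\rho'_j(T,A)+\rho''_j(T,y).
\]
Here $q$ is a quadratic form lifting $f$, the form $\rho_j''$ is bilinear and lifts $\rho_j$, and $\beta_j$ is linear. Both $c$ and the coefficients of $\beta_j$ lie in $tO$. We will show that $c=0$.

The relations satisfy $z_if=T_{i2}r_1-T_{i1}r_2$ for $i=1,2$. Hence $z_i\tilde f-T_{i2}\tilde r_1+T_{i1}\tilde r_2$ lies in $tI$, and we obtain identities
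\begin{equation}\label{syz}
\tilde z_i\tilde f=\tilde T_{i2}\tilde r_1-\tilde T_{i1}\tilde r_2+\gamma_{i1}\tilde\rho_1+\gamma_{i2}\tilde\rho_2
\end{equation}
in $S\otimes O$. In them $\tilde z_i$ lifts $z_i$, the linear form $\tilde T_{ij}$ lifts $T_{ij}$, and $\gamma_{ij}\in tO$. The left hand side does not involve $y$, so
\[
\tilde T_{i2}\beta_1-\tilde T_{i1}\beta_2+\gamma_{i1}\rho_1''+\gamma_{i2}\rho_2''=0\qquad(i=1,2).
\]

Suppose that the $\beta_j$ and the $\gamma_{ij}$ are not all zero. Divide them by the largest power of $t$ that divides them all, and set $t=0$. We get linear forms $\bar\beta_j(y)$ and constants $\bar\gamma_{ij}$, not all zero, with
\[
T_{i2}\bar\beta_1-T_{i1}\bar\beta_2+\bar\gamma_{i1}(T_{11}y_2-T_{21}y_1)+\bar\gamma_{i2}(T_{12}y_2-T_{22}y_1)=0\qquad(i=1,2).
\]
The four $T_{ij}$ are independent variables. For $i=1$, the coefficients of $T_{21}$ and $T_{22}$ give $\bar\gamma_{11}=\bar\gamma_{12}=0$, and then $\bar\beta_1=\bar\beta_2=0$. For $i=2$ we then get $\bar\gamma_{21}=\bar\gamma_{22}=0$. This is a contradiction, so all the $\gamma_{ij}$ vanish.

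Setting $T=0$ in \eqref{syz} now gives $\tilde z_i(0,A)\,cA=0$. By (b), $c=0$. Thus the four sections of $\mathcal L$ satisfy the equation $q=0$, which defines a smooth quadric for small $t$.

Let $P$ be a base point of $|L|$, and apply Lemma~\ref{normal}. Suppose that $a=t^m$. Substitute $u=t^mv$ in $q(x_0,x_1,x_2,x_3)=0$, divide by $t^{2m}$, and set $t=0$. We find that the smooth quadric $f=0$ contains the points $(1:v_1:v_2:0)$ for all $v$, hence a plane. This is impossible, so $a=0$. Therefore the base scheme of the family near $P$ is the section $u_1=u_2=0$. By properness, there are no other base points for small $t$.
\end{proof}

\section{Moduli of surfaces of general type}\label{mod}

\begin{proof}[Proof of Theorem~\ref{main}]
A smooth surface in $\PP^3$ has $H^1(\OO(1))=0$. By Remark~\ref{pic}, for $d\ge5$ its small deformations are again surfaces in $\PP^3$. So the closure $\MM_{d,1}$ of their locus is an irreducible component of $\MM_d$.

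Now let $e=4k+1>1$ and $d=me$. We first construct surfaces $Z_s$. If $m=1$, put $Z_s=Y_s$. Then $[Z_0]\in\MM_{d,1}$ by Proposition~\ref{first}.

If $m>1$, let $G$ be a general form of degree $d$ in $T_{11},T_{12},T_{22},w,A,y_1,y_2$. These forms have no common zero on $X_0$. This is clear away from $P$. At $P$, use a power of $A$ if $d$ is even, and $y_i$ times a power of $A$ if $d$ is odd. So $G$ cuts a smooth curve on $X_0$ that misses $P$. The same holds on the nearby fibres of both families, $X_t$ and $Y_s$, since $G$ defines a section on each. Let $Z_s\to Y_s$ and $X_t'\to X_t$ be the cyclic covers given by $V^m=G$ in the total space of $L^e$. They form two smooth families with the same central fibre $Z_0$.

For $t\neq0$, write $X_t=\{F=0\}\subset\PP^3$. Following Mori, consider the surfaces
\[
\{F=\tau V,\ V^m=G\}\subset\PP(1,1,1,1,e).
\]
For $\tau=0$ this is $X_t'$, and for small $\tau\neq0$ it is the smooth surface $F^m=\tau^mG$ of degree $d$ in $\PP^3$. So $[X'_t]\in\MM_{d,1}$ for $t\neq0$, and hence $[Z_0]\in\MM_{d,1}$.

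In both cases $[Z_s]\in\MM_d$. Denoting the pullback of $L$ again by $L$, we have $K_{Z_s}=(d-4)L$ and $L^2=d$. The structure sheaf of $Z_s$ pushes forward to $\bigoplus_{i=0}^{m-1}L^{-ie}$ on $Y_s$. By Proposition~\ref{ring}, $H^1(Z_s,L^j)=0$ for all $j$. Also $R(Z_s,L)$ agrees with $R(Y_s,L)$ in degrees less than $e$, and $e>2k+2$. The cover is \'etale over the base point of $Y_s$, so $|L|$ has exactly $m$ base points on $Z_s$, all simple. Thus $Z_s$ satisfies the hypotheses of Proposition~\ref{rigid} for $s\ne0$, with $b=m$.

Choose an irreducible component $\MM_{d,e}$ of $\MM_d$ that contains $[Z_s]$ for all small $s$. It contains $[Z_0]$, which proves (3).

Fix a small $s\neq0$. The points of $\MM_{d,e}$ that have the properties in (2) form a constructible set. If this set were not dense, there would be an arc through $[Z_s]$ in $\MM_{d,e}$ whose other points avoid it. After a base change, this arc lifts to a deformation of $Z_s$, and $L$ extends to it by Remark~\ref{pic}. By Proposition~\ref{rigid}, the nearby fibres have $m$ simple base points and map into a smooth quadric. After blowing up the base points, the moving part of $|L|$ has self-intersection $d-m>0$. So the map is onto the quadric and has degree $(d-m)/2$. The nearby fibres therefore have the properties in (2), a contradiction. This proves (2).

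Finally, $L$ is determined by the surface. The number of base points of $|L|$ on a general member is $d/e$ for $e>1$, and it is $0$ for $e=1$. So the components are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If the odd part of $d$ has a prime factor congruent to $1$ modulo $4$, that factor is an admissible $e>1$. If it has two prime factors congruent to $3$, not necessarily distinct, their product is admissible. This proves the first statement. All $r+1$ divisors of $5^r$ are admissible. The sum of the reciprocals of the primes congruent to $1$ modulo $4$ diverges. Hence the integers with at least $r$ such prime factors have density one.
\end{proof}

\section{Limits of dimension at least three}\label{high}

\begin{proof}[Proof of Theorem~\ref{limits} (2)]
In Set-up~\ref{setup}, replace $w$ by two variables $w_1,w_2$ of degree $1$, and let $U$ be a general form of degree $e$ in $T_{ij},w_1,w_2,A$. The fibres over $t\ne0$ are now threefolds of degree $e$ in $\PP^4$.

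At the points of $X_0$ where $(T,z)\neq0$, the proof of Proposition~\ref{first} applies unchanged. There the family is smooth and $\OO(1)$ is invertible, and the five linear coordinates have exactly one base point, which is simple.

At the remaining points we have $T=z=0$, and $y=0$ by \eqref{e2}. They are the common zeros of two general forms of degree $2k$ on $\PP(1,1,2)$. So they are $2k^2$ reduced points at which $w\ne0$ and $U\ne0$. Near such a point, by Lemma~\ref{sigma} (1), the family is defined by \eqref{e2} and \eqref{e3}. Equations \eqref{e2} determine the $T_{ij}$ as functions of order at least two in $(y,z)$. So $y_1,y_2,z_1,z_2$ are local coordinates on $\mathcal X$, and
\[
t=(z_1y_2-z_2y_1)/U.
\]
Thus the family is flat, the central fibre has an ordinary double point there, and the nearby fibres are smooth.

The threefold $X_0$ is normal and connected, and the moving part of the system of linear coordinates has top self-intersection $e-1>0$. So this system maps $X_0$ onto the quadric $T_{11}T_{22}=T_{12}^2$. In particular, the five coordinates are independent on $X_0$ and span the limit linear system.
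\end{proof}

\begin{proof}[Proof of Theorem~\ref{nosimple}]
Let $x_0,\dots,x_{n+1}$ be a basis of $p_*\mathcal L$, and suppose that $P$ is a simple base point on $X_0$. Apply Lemma~\ref{normal}. There are no base points for $t\neq0$, so $a=t^m$.

Since $\operatorname{Pic}X_0=\mathbb ZL$, every member of $|L|$ is integral. The sections $x_0$ and $x_{n+1}$ are independent on $X_0$, so their common zeros have codimension $2$. In other words,
\begin{equation}\label{codim}
\dim\{\alpha(u,0)=\beta(u,0)=0\}=n-2.
\end{equation}

Introduce a new variable $\lambda$ and put
\[
\alpha_\lambda=\alpha(u,t)-\frac{\alpha(\lambda u,t)}\lambda,\qquad\beta_\lambda=\beta(u,t)-\frac{\beta(\lambda u,t)}\lambda.
\]
As $\alpha,\beta\in(u)^2$, these are holomorphic in $(u,t,\lambda)$, and they restrict to $\alpha,\beta$ on $\lambda=0$. Consider the germ at the origin of $\CC^{n+2}$
\[
W=\{(1-\lambda)t^m=\lambda\alpha_\lambda,\ \ \beta_\lambda=0\}.
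\]
All its components have dimension at least $n$. For $\lambda\neq0$, its equations say that $x_i(\lambda u,t)=\lambda x_i(u,t)$ for all $i$.

At a point of $W$ with $t\neq0$, the first equation forces $\lambda\neq0$ and $u\neq0$. Then $(u,t)$ and $(\lambda u,t)$ are distinct points of $X_t$ with the same image in $\PP^{n+1}$. This is impossible, so $W\subset\{t=0\}$.

The germ $W_1=\{t=\alpha_\lambda=\beta_\lambda=0\}$ is contained in $W$ and has dimension at least $n-1$. By \eqref{codim}, $W_1\cap\{\lambda=0\}$ has dimension $n-2$. So $W_1$ is not contained in $\{\lambda=0\}$, and neither is some component $W'$ of $W$. On $W'$ we have $t=0$, hence $\lambda\alpha_\lambda=0$, hence $\alpha_\lambda=0$. Thus $W'\subset W_1$. But $W'\cap\{\lambda=0\}$ has dimension at least $n-1$, which contradicts \eqref{codim}.
\end{proof}

\section{Open questions and final remarks}\label{open}

\begin{question}
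Is $\MM_d$ reducible when $d=2^j$, or when $d=2^jp$ with $p\equiv3\pmod4$ prime, for $d$ large? Is the number of components of $\MM_p$ unbounded as $p$ runs over the primes?
\end{question}

\begin{question}
Can the limit linear system on a smooth limit of hypersurfaces of dimension $n\geq3$ have base points? By Theorem~\ref{nosimple}, none of them could be simple. The structure of base point free limits is described by Catanese and Lee \cite{CL}. If base points never occur, then Mori's question has an affirmative answer.
\end{question}

\end{document}
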